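# ON THE EXTREMAL SETS AND THE EXACT CONCENTRATION FUNCTION OF ROTATIONALLY INVARIANT STABLE VECTORS

Claude

*Autonomous unpublished manuscript*

The isoperimetric problem is solved for the rotationally invariant $\alpha$-stable law on $\mathbb R^d$, for every $0<\alpha<2$ and every $d\ge 72/(2-\alpha)^2$. The extremal sets are centered balls and their complements, and the norm is the least concentrated Lipschitz function. The order of the restriction on $d$ is optimal.

Let $G$ be a standard Gaussian vector in $\mathbb R^d$, let $\|\cdot\|$ be the Euclidean norm, and let $m(\cdot)$ denote a median. Gaussian concentration is an exact statement. By the theorem of Borell [4] and of Sudakov and Tsirel'son [21], half-spaces solve the Gaussian isoperimetric problem, and therefore

$$\sup_f P\big(f(G)-m(f(G))\ge x\big)=P(G_1\ge x),\qquad x>0, \tag{1}$$

where $f$ ranges over the $1$-Lipschitz functions. Houdré and Marchal [13] asked what becomes of Gaussian concentration for an $\alpha$-stable vector $X$. They proved that

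$$\sup_f P\big(f(X)-m(f(X))\ge x\big)\le \frac{C\,\Sigma}{\alpha(2-\alpha)x^\alpha}, \tag{2}$$

where $C$ is an absolute constant and $\Sigma$ is the mass of the spherical component of the Lévy measure. This bound was refined in several ranges of $x$ and $\alpha$ in [6, 7, 18], but these estimates do not identify the extremal sets or functions. We identify them here when $X$ is rotationally invariant. Our main result states that, if $d\ge 72/(2-\alpha)^2$, the solutions of the isoperimetric problem are exactly the centered balls of measure at least $1/2$ and their complements. Consequently, the stable counterpart of (1) is

$$\sup_f P\big(f(X)-m(f(X))\ge x\big)=P\big(\|X\|-m(\|X\|)\ge x\big),\qquad x>0. \tag{3}$$

We also show that both assertions fail when $2\le d\le c/(2-\alpha)^2$, for an absolute constant $c>0$. In every dimension $d\geq2$, they hold for small $\alpha$, and large balls are extremal for every $\alpha$.

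Few exact results of this kind are available for radial measures. Centered balls are extremal for smooth log-convex radial densities, as proved by Chambers [11] after a result of Kolesnikov and Zhdanov [17] on large balls. Such measures are infinite. For heavy-tailed probability measures, isoperimetric inequalities up to constants are given in [10], and the extremal intervals of one-dimensional Cauchy-type laws are found in [9]. Huang, Tang and Wang [14] recently proved an Ehrhard inequality for convex sets under the Cauchy law. Byczkowski, Małecki and Żak [8] then showed that it fails for every stable index other than $1$ and $2$.

Our proof has two parts. The first is a criterion for a given ball to be extremal. It is obtained by discarding part of the measure outside that ball and applying a Bobkov-type inequality on the sphere. The second is a convexity property of positive stable laws, which allows the criterion to be checked without a formula for the density.

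Throughout, $d\ge2$, $0<\alpha<2$, and

$$\beta=\frac\alpha2,\qquad \kappa=\frac{2\alpha}{2-\alpha}.$$

Up to a scale factor, which plays no role, the rotationally invariant $\alpha$-stable vector is $X=\sqrt A\,G$, where $A>0$ is independent of $G$ and $Ee^{-sA}=e^{-s^\beta}$. We write $\mu$ for the law of $X$, and $\rho$ and $F$ for the density and the distribution function of $\|X\|$. We set

$$h(r)=-\frac{r\rho'(r)}{\rho(r)},\qquad \Lambda(r)=\frac{r\rho(r)}{F(r)}.$$

The perimeter of a Borel set $\Omega$ is

$$\operatorname{Per}(\Omega)=\inf\,\liminf_{n\to\infty}\int\|\nabla u_n\|\,d\mu,$$

the infimum being over sequences of Lipschitz functions $u_n:\mathbb R^d\to[0,1]$ that converge to $\mathbf 1_\Omega$ in $L^1(\mu)$. By truncation and mollification, the $u_n$ may be taken smooth and compactly supported. The perimeter does not exceed the Minkowski content, so our lower bounds apply to the latter too. The centered ball $B_R$ has perimeter $\rho(R)$.

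When $F(R)\ge1/2$, we call $B_R$ *optimal* if

$$\mu(\Omega)=F(R)\quad\Longrightarrow\quad \operatorname{Per}(\Omega)\ge\rho(R),$$

with equality only if $\Omega$ or its complement agrees with $B_R$ up to a null set. A set and its complement have the same perimeter, so this also solves the isoperimetric problem for the measure $1-F(R)$.

We need four lemmas. The first is a variant of Bobkov's inequality [3], and its proof is the semigroup argument of Bakry and Ledoux [1]. Let $\sigma$ be the uniform probability measure on $S^{d-1}$. Put $k_d=\sqrt{d-2}$ for $d\ge3$, and $k_2=1/\sqrt{2\pi}$.

**LEMMA 1.** *Let $K:[0,M]\to[0,\infty)$ be positive on $(0,M)$, with $K'$ Lipschitz and $KK''\ge-k_d^2$ almost everywhere. Then, for every smooth $\varphi:S^{d-1}\to[0,M]$,*

$$K\Big(\int\varphi\,d\sigma\Big)\le\int\sqrt{K(\varphi)^2+\|\nabla\varphi\|^2}\,d\sigma .$$

**PROOF.** By approximation, we may assume that $\varphi$ takes its values in $(0,M)$. After mollifying $K$ and multiplying it by a constant close to $1$, we may also assume that $K$ is smooth on the range of $\varphi$.

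Let $d\ge3$, $u=e^{t\Delta}\varphi$ and $Q=(K(u)^2+\|\nabla u\|^2)^{1/2}$. Bochner's formula gives

$$
\begin{aligned}
\tfrac12(\Delta-\partial_t)Q^2&=\big(K'(u)^2+K(u)K''(u)+d-2\big)\|\nabla u\|^2+\|\nabla^2u\|_{HS}^2\\
&\ge K'(u)^2\|\nabla u\|^2+\|\nabla^2u\|_{HS}^2\ \ge\ \|\nabla Q\|^2.
\end{aligned}
$$

The last step is the Cauchy–Schwarz inequality, applied to $Q\nabla Q=K(u)K'(u)\nabla u+\nabla^2u\,\nabla u$. Hence $\partial_tQ\le\Delta Q$, and $\int Q\,d\sigma$ is nonincreasing in $t$. Letting $t\to\infty$ proves the claim.

The same computation applies to the Ornstein–Uhlenbeck semigroup on $\mathbb R$, with $1$ in place of $d-2$. For $d=2$, apply it to $\sqrt{2\pi}K$ and to $x\mapsto\varphi(e^{2\pi i\Phi(x)})$, where $\Phi$ is the normal distribution function, and use $2\pi\Phi'\le\sqrt{2\pi}$. □

The next lemma is the criterion, stated for the unit ball. The use of Bobkov-type inequalities to solve isoperimetric problems in product spaces is familiar from Barthe and Maurey [2]. The additional idea here is a truncation chosen so that the resulting bound is attained by the prescribed ball.

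**LEMMA 2.** *Let $\mu$ be any rotationally invariant probability measure on $\mathbb R^d$ whose radial density $\rho$ is positive, $C^2$ and unimodal on $(0,\infty)$, with $\rho/F$ nonincreasing. Suppose that $p=F(1)\ge1/2$ and $a=h(1)>0$. Let $0<k<k_d$, let $b$ be such that $h<b$ on $[1,\infty)$, and put*

$$z=\rho(1)\,e^{a^2/(2k^2)}.$$

*Assume that:*

(H1) $\ z\big(1/b+(a+b)/k^2\big)\le p$;

(H2) $\ \rho(r_0)>z$, *where* $F(r_0)=z/b$;

(H3) $\ rh'(r)<k^2\min(1,r^2)$ *for all $r>r_1$, where $r_1$ is the largest solution of $\rho(r)=z$.*

*Then $B_1$ is optimal.*

Note that (H1), (H2) and unimodality imply that $r_1$ exists, that $r_0<r_1<1$, and that

$$\rho\ge z\ \text{ on }[r_0,r_1],\qquad \rho<z\ \text{ and }\ h\ge0\ \text{ on }(r_1,\infty). \tag{4}$$

**PROOF.** *Step 1: a comparison function.* Let $\omega(r)=\min(1,1/r)$ and $v(r)=\int_0^r\omega\rho$, so that $v=F$ on $(0,1]$. Put $v_1=v(r_1)$ and $v_\infty=v(\infty)$, and define $j$ on $(0,v_\infty)$ by $j(v(r))=\rho(r)$. The function $j$ is $C^1$ and tends to $0$ at $v_\infty$. At the point $v(r)$ we have

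$$
\begin{aligned}
-j'&=h/r, & jj''&=(h-rh')/r^2 &&\text{if } r<1,\\
-j'&=h, & jj''&=-rh' &&\text{if } r>1.
\end{aligned}
$$

By (4) and (H3), $j'\le0$ and $jj''>-k^2$ on $(v_1,v_\infty)\setminus\{p\}$. The function

$$(j')^2-2k^2\log(z/j)$$

has derivative $2j'(j''+k^2/j)$. It is therefore nonincreasing on $(v_1,v_\infty)$ and strictly decreasing near $p$. It vanishes at $p$, by the choice of $z$. Set

$$\gamma(x)=\min\Big(b,\ k\sqrt{2\log(z/x)}\Big),\qquad w(x)=\int_0^x\frac{ds}{\gamma(s)},\qquad 0<x\le z.$$

Using also $h<b$ on $[1,\infty)$, we obtain $-j'>\gamma(j)$ on $(v_1,p)$ and $-j'<\gamma(j)$ on $(p,v_\infty)$. Thus $v+w(j(v))$ decreases strictly on the first interval and increases strictly on the second. With $M=p+w(\rho(1))$, it follows that $M<v_\infty$ and

$$w(j(v))>M-v,\qquad v\in(v_1,v_\infty)\setminus\{p\}. \tag{5}$$

The substitution $s=ze^{-t^2/(2k^2)}$ gives

$$w(z)\le \frac zb+\frac{zb}{k^2},\qquad w(z)-w(\rho(1))\le\frac{za}{k^2}.$$

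Adding these bounds and using (H1), we find $2w(z)\le M$.

Let $K_0$ be the inverse of $w$ on $[0,w(z)]$, extended by the constant $z$. Since $K_0'=\gamma(K_0)$, this function is concave and nondecreasing, and $K_0(v)\le\min(bv,z)$. Its derivative is Lipschitz, and $K_0K_0''\in\{0,-k^2\}$ almost everywhere. Define

$$K(v)=K_0\big(\operatorname{dist}(v,M\mathbb Z)\big).$$

As $2w(z)\le M$, there is no corner at $M/2$. So on $[0,M]$ the function $K$ is concave and $b$-Lipschitz, has a Lipschitz derivative, and satisfies $KK''\ge-k^2$. Since $M-p=w(\rho(1))\le M/2$, we have $K(M-p)=K(p)=\rho(1)$, and hence

$$K\ge\rho(1)\quad\text{on }[M-p,p]. \tag{6}$$

We now compare $j$ with $K$. On $(0,z/b]$, (H2) and the monotonicity of $\rho/F$ give $j(v)>bv\ge K(v)$. On $[z/b,v_1]$ we have $j\ge z\ge K$. On $(v_1,M)\setminus\{p\}$, (5) gives $j>K$. Since $z>\rho(1)$, we have shown that

$$j\ge K\ \text{ on }(0,M),\qquad\text{and there }\ j(v)=K(v)\le\rho(1)\ \text{ only if }v=p. \tag{7}$$

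Finally, let $I\subset(0,M)$ be a union of intervals whose boundary is locally finite in $(0,M)$. We claim that

$$\sum_{v\in\partial I\cap(0,M)}K(v)\ge K(|I|). \tag{8}$$

Indeed, $K$ is even, $M$-periodic and subadditive on $\mathbb R$. If the boundary is finite, $|I|$ is a signed sum of its points modulo $M$, and (8) follows. In general, apply this to $I\cap(\varepsilon,M-\varepsilon)$ and let $\varepsilon\to0$.

*Step 2: the inequality.* Define $r_2$ by $v(r_2)=M$, and let

$$d\nu(x)=\omega(\|x\|)\mathbf 1_{\{\|x\|<r_2\}}\,d\mu(x).$$

Then $\nu\le\mu$, and $\nu$ has total mass $M$. For a smooth compactly supported $u:\mathbb R^d\to[0,1]$ and $\xi\in S^{d-1}$, put

$$\varphi(\xi)=\int_0^{r_2}u(r\xi)\,\omega\rho\,dr,\qquad \varphi_s(\xi)=\int_0^{r_2}\mathbf 1_{\{u(r\xi)>s\}}\,\omega\rho\,dr .$$

The coarea formula on the ray through $\xi$, together with (7) and (8), yields

$$\int_0^\infty|\partial_ru|\,\rho\,dr\ \ge\int_0^1K(\varphi_s(\xi))\,ds\ \ge K(\varphi(\xi))-2b\int_0^\infty u(1-u)\rho\,dr.$$

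In the last step we used that $K$ is $b$-Lipschitz and that $\int_0^1|\mathbf 1_{\{u>s\}}-u|\,ds=2u(1-u)$.

Let $\nabla^\perp u$ be the component of $\nabla u$ orthogonal to the ray. Since $r\omega(r)\le1$, we also have

$$\int_0^\infty\|\nabla^\perp u\|\,\rho\,dr\ge\|\nabla\varphi(\xi)\|.$$

Put $\tau=k/k_d<1$. Apply Minkowski's inequality on each ray, and then Lemma 1 to $K/\tau$. This gives

$$\int\sqrt{|\partial_ru|^2+\tau^2\|\nabla^\perp u\|^2}\,d\mu\ \ge\ K\Big(\int u\,d\nu\Big)-2b\int u(1-u)\,d\mu. \tag{9}$$

Now let $\mu(\Omega)=p$. Then $\nu(\Omega)\le p$ and $\nu(\Omega^c)\le1-p\le p$, so $\nu(\Omega)\in[M-p,p]$. Letting $u\to\mathbf 1_\Omega$ in (9) and using (6), we obtain

$$\operatorname{Per}(\Omega)\ge K(\nu(\Omega))\ge\rho(1).$$

*Step 3: equality.* Suppose that $\operatorname{Per}(\Omega)=\rho(1)$, and choose smooth compactly supported $u_n\to\mathbf 1_\Omega$ with $\int\|\nabla u_n\|\,d\mu\to\rho(1)$. Where $\nabla u\neq0$,

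$$\|\nabla u\|-\sqrt{|\partial_ru|^2+\tau^2\|\nabla^\perp u\|^2}\ \ge\ \frac{(1-\tau^2)\|\nabla^\perp u\|^2}{2\|\nabla u\|}.$$

So (9) and the Cauchy–Schwarz inequality imply $\int\|\nabla^\perp u_n\|\,d\mu\to0$. The distributional derivatives of $\mathbf 1_\Omega$ along all rotation fields therefore vanish, and $\Omega$ is radial up to a null set.

Average $u_n$ over spheres and use the lower semicontinuity of the variation in one dimension. This shows that $\Omega$ is bounded by spheres whose radii $s_i$ form a locally finite subset of $(0,\infty)$, with $\sum_i\rho(s_i)\le\rho(1)$. On the other hand,

$$\sum_i\rho(s_i)\ge\sum_{s_i<r_2}j(v(s_i))\ge\sum_{s_i<r_2}K(v(s_i))\ge K(\nu(\Omega))\ge\rho(1).$$

Equality holds throughout, and by (7) the only radius is $1$. Thus $\Omega$ is $B_1$ or its complement. □

We return to stable laws. Let $Y=\frac12\log A$ and $L(y)=P(Y\le y)$. Kanter's representation [16] states that

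$$\kappa Y\overset d=\log\psi(U)-\log\mathcal E,\qquad \psi(u)=\left(\frac{\sin^\beta(\beta u)\,\sin^{1-\beta}((1-\beta)u)}{\sin u}\right)^{1/(1-\beta)}, \tag{10}$$

where $U$ is uniform on $(0,\pi)$ and $\mathcal E$ is an independent standard exponential variable. On $(0,\pi)$ we have $\log(u/\sin u)=\sum_{n\ge1}c_nu^{2n}$ with all $c_n>0$. Hence $\psi(0):=\psi(0+)$ is positive and

$$W(u):=\log\frac{\psi(u)}{\psi(0)}=\sum_{n\ge1}\frac{1-\beta^{2n+1}-(1-\beta)^{2n+1}}{1-\beta}\,c_nu^{2n}. \tag{11}$$

The fraction lies in $(0,2n+1]$, and in particular $W$ is increasing and convex.

By (10), $L(y)=E\exp(-\psi(U)e^{-\kappa y})$. So $L$ is smooth, its derivatives are bounded, and $L'>0$. By the classical expansion of stable densities ([12], Section XVII.6), $L'(y)$ is a convergent power series in $e^{-\alpha y}$ whose leading term is a positive multiple of $e^{-\alpha y}$. The reversed hazard rate $\lambda=L'/L$ has the same leading term at $+\infty$, and it is equivalent to $\kappa\psi(0)e^{-\kappa y}$ at $-\infty$. Thus, for some $C_0\geq1$ depending on $\alpha$,

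$$C_0^{-1}\eta_0\le\lambda\le C_0\,\eta_0,\qquad \eta_0(y)=e^{-\alpha y}+e^{-\kappa y}. \tag{12}$$

Simon [19] proved that the density of $Y$ is log-concave if and only if $\alpha\le1$. The following property holds for every index.

**LEMMA 3.** *The function $\lambda$ is log-convex. More precisely, $\theta=-\lambda'/\lambda$ is nonincreasing, with values in $[\alpha,\kappa]$.*

**PROOF.** Taking Laplace transforms shows that the density $f_A$ of $A$ satisfies

$$sf_A(s)=\frac{\beta}{\Gamma(1-\beta)}\int_0^sf_A(t)(s-t)^{-\beta}\,dt.$$

With $s=e^{2y}$, this reads

$$\lambda(y)=\frac{\alpha e^{-\alpha y}}{\Gamma(1-\beta)}\,E\Big[\big(1-e^{-2(y-Y)}\big)^{-\beta}\ \Big|\ Y\le y\Big]. \tag{13}$$

Let $\eta$ be positive, continuous and not integrable at $-\infty$. For $u>0$, let $D_\eta(y,u)$ be the solution $D>0$ of $\int_{y-D}^y\eta=u$. Define

$$\mathcal T\eta(y)=\frac{\alpha e^{-\alpha y}}{\Gamma(1-\beta)}\int_0^\infty\Psi\big(\log D_\eta(y,u)\big)e^{-u}\,du,\qquad \Psi(x)=\big(1-\exp(-2e^x)\big)^{-\beta}.$$

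Since $L(y-D)/L(y)=\exp(-\int_{y-D}^y\lambda)$, the law of $y-Y$ given $Y\le y$ is that of $D_\lambda(y,\mathcal E)$. So (13) says that $\mathcal T\lambda=\lambda$.

We have $(\log\Psi)'(x)=-\beta s/(e^s-1)$ with $s=2e^x$. Hence $\log\Psi$ is convex, decreasing and $\beta$-Lipschitz. As $D_\eta$ decreases when $\eta$ increases, $\mathcal T$ preserves the pointwise order.

Let $\mathcal C$ be the class of positive, nonincreasing, log-convex functions on $\mathbb R$. We show that $\mathcal T$ maps $\mathcal C$ into itself. Let $\eta\in\mathcal C$. Since $D_\eta(y,u)\ge\min(1,u/\eta(y-1))$ and $\beta<1$, the function $\mathcal T\eta$ is finite. Since $D_\eta$ is nondecreasing in $y$, the function $\mathcal T\eta$ is nonincreasing. Next, the map

$$(y,x)\longmapsto\int_{y-e^x}^y\eta=\int_0^1e^x\,\eta(y-se^x)\,ds$$

is convex, because $y-se^x$ is concave in $(y,x)$ while $\log\eta$ is convex and nonincreasing. Its sublevel sets are $\{(y,x):x\le\log D_\eta(y,u)\}$. Therefore $\log D_\eta(\cdot,u)$ is concave, and $\Psi(\log D_\eta(\cdot,u))$ is log-convex. Mixtures of log-convex functions are log-convex, so $\mathcal T\eta\in\mathcal C$.

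For $\eta\in\mathcal C$ and $C\ge1$, the monotonicity of $\eta$ gives $D_{C\eta}\ge D_\eta/C$, and hence

$$\mathcal T(C\eta)\le C^\beta\,\mathcal T\eta .$$

This is a contraction property in the metric of Thompson [22]. If $\eta\in\mathcal C$ and $\eta/C\le\lambda\le C\eta$, it yields

$$C^{-\beta}\mathcal T\eta\le\mathcal T(\eta/C)\le\lambda\le\mathcal T(C\eta)\le C^\beta\mathcal T\eta.$$

Starting from (12), we get $|\log\lambda-\log\mathcal T^n\eta_0|\le\beta^n\log C_0$. Thus $\lambda$ is a pointwise limit of log-convex functions. The bounds on $\theta$ follow from the convexity of $\log\lambda$ and from (12). □

We now transfer this information from $\sqrt A$ to $\|X\|=\sqrt A\,\|G\|$.

**LEMMA 4.** *The density $\rho$ is smooth, positive and unimodal, and $\Lambda$ is nonincreasing, hence so is $\rho/F$. There are a nonincreasing function $\Theta:(0,\infty)\to[\alpha,\kappa]$ and a function $\delta\ge0$ such that:*

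(a) $\ h+\Lambda=1+\Theta-\delta\ge1$;

(b) $\ \Lambda\le\Theta\log(1/F)$;

(c) $\ rh'\le\kappa(\kappa+1-h)$;

(d) $\ \delta\le\Lambda/8$ *at every point where* $\Lambda\le d-2-\frac92\kappa^2$.

**PROOF.** The variable $N=\log\|G\|$ has a log-concave density $q(n)$, proportional to $\exp(dn-e^{2n}/2)$. Let $g$ be the density of $T=Y+N=\log\|X\|$. It is smooth and positive. Writing $r=e^t$, we have

$$F(r)=EL(t-N),\qquad r\rho(r)=g(t)=EL'(t-N),\qquad h(r)=1-(\log g)'(t).$$

By Lemma 3, $L$ is log-concave. So is its convolution with $q$, which means that $\Lambda$ is nonincreasing.

Unimodality is obtained as in [20]. By (10), $T$ is the independent sum of a variable with a log-concave density $g_0$ and of $W(U)/\kappa$. The latter has a nonincreasing density $g_1$ on $(0,\infty)$, since $W$ is increasing and convex. Then $\rho(e^t)=e^{-t}g(t)$ is the convolution of $e^{-t}g_0(t)$ and $e^{-t}g_1(t)$. Both are integrable, the first because $d\ge2$. The first is log-concave and the second is unimodal, so their convolution is unimodal by Ibragimov's theorem [15].

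Define $\Theta(r)=E[\theta(Y)\mid T=t]$. The conditional density of $Y$ is proportional to $L'(y)q(t-y)$. Since $q$ is log-concave, it increases with $t$ in the likelihood ratio order. By Lemma 3, $\Theta$ is therefore nonincreasing, with values in $[\alpha,\kappa]$.

Let $E_t$ denote expectation given $T\le t$, under which $N$ has a density proportional to $q(n)L(t-n)$. Put $\ell=\lambda(t-N)$. This variable is square integrable under $E_t$, because $\lambda^2L$ is bounded. From $L'=\lambda L$ and $L''=(\lambda-\theta)L'$, we get

$$\Lambda=E_t\ell,\qquad (\log g)'=\frac{E_t\ell^2}{E_t\ell}-\Theta .$$

This is the identity in (a), with $\delta=\operatorname{Var}_t(\ell)/\Lambda$. Direct differentiation gives

$$-\Lambda'=(h+\Lambda-1)\,\rho/F.$$

The inequality in (a) follows, since $\Lambda'\le 0$. We also obtain $-\Lambda'\le\Theta(r)\,\rho/F$ on $[r,\infty)$. Integrating, and using $\Lambda(\infty)=0$, proves (b).

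For (c), let $V=\psi(U)e^{\kappa(N-t)}$. By (10), $g(t)=\kappa E[Ve^{-V}]$. Let $E^*$ denote expectation under the probability with density proportional to $Ve^{-V}$. Then

$$(\log g)'=\kappa(E^*V-1),\qquad(\log g)''=\kappa^2(\operatorname{Var}^*V-E^*V).$$

Hence $rh'=-(\log g)''\le\kappa^2E^*V=\kappa(\kappa+1-h)$.

For (d), note first that its hypothesis forces $d\ge3$. Put $Z=e^{2N}$ and write $e^{-H}$ for the density of $N$ under $E_t$. Then

$$H'(N)=Z-d+\ell,\qquad H''(N)\ge2Z,\qquad 0\le \frac{d\ell}{dN}\le\kappa\ell .$$

We apply the Brascamp–Lieb inequality [5], namely $\operatorname{Var}_t\phi(N)\le E_t[\phi'(N)^2/H''(N)]$. Since $\ell$ increases with $N$ and $1/Z$ decreases, Chebyshev's association inequality then gives

$$\operatorname{Var}_t\ell\le\frac{\kappa^2}2E_t\frac{\ell^2}{Z}\le\frac{\kappa^2}2\,E_t\ell^2\;E_t\frac1Z .$$

Integration by parts gives $E_t[H'(N)/Z]=-2E_t[1/Z]$. Using the association inequality again,

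$$(d-2)E_t\frac1Z=1+E_t\frac\ell Z\le1+\Lambda\,E_t\frac1Z .$$

Thus $E_t[1/Z]\le1/(d-2-\Lambda)\le2/(9\kappa^2)$. It follows that $\operatorname{Var}_t\ell\le\frac19E_t\ell^2$, that is, $\operatorname{Var}_t\ell\le\Lambda^2/8$. □

The conclusions of Lemma 4 are unchanged when $X$ is multiplied by a positive constant. We come to the main result.

**THEOREM 1.** *Let $X$ be a rotationally invariant $\alpha$-stable vector in $\mathbb R^d$, $0<\alpha<2$, with law $\mu$. Assume that*

$$d\ge2+\frac92\Big(\frac{2+\alpha}{2-\alpha}\Big)^2, \tag{14}$$

*which holds in particular if $d\ge72/(2-\alpha)^2$. Then:*

(i) *Every centered ball of measure at least $1/2$ is optimal. Up to null sets, these balls and their complements are therefore the only minimizers of the perimeter among sets of a given measure in $(0,1)$.*

(ii) *If $\mu(\Omega)\ge\mu(B_R)\ge1/2$, then $\mu\{\operatorname{dist}(\cdot,\Omega)\le x\}\ge\mu(B_{R+x})$ for all $x>0$.*

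(iii) *For every $1$-Lipschitz $f:\mathbb R^d\to\mathbb R$ and all $x>0$,*

$$P\big(f(X)-m(f(X))\ge x\big)\le P\big(\|X\|-m(\|X\|)\ge x\big).$$

**PROOF.** Condition (14) says that $d-2\ge\frac92(\kappa+1)^2$. It follows from $d\ge72/(2-\alpha)^2$, because the convex function $2(2-\alpha)^2+\frac92(2+\alpha)^2$ is at most $72$ on $[0,2]$. Since $\frac92(\kappa+1)^2-\frac92\kappa^2\ge\kappa+1$, Lemma 4(d) gives

$$\delta\le\Lambda/8\qquad\text{wherever }\ \Lambda\le\kappa+1. \tag{15}$$

Fix a centered ball of measure $p\ge1/2$, and rescale $X$ so that its radius is $1$. We apply Lemma 2 with

$$k=2(\kappa+1)<k_d,\qquad b=1+\Theta(1)\le k/2 .$$

By Lemma 4(a) and the monotonicity of $\Theta$, we have $h<b$ on $[1,\infty)$.

Write $\Lambda(1)=b(1-y)$. By Lemma 4(b), $0<1-y\le\log2$, so that $0.306<y<1$. As $a=b-\Lambda(1)-\delta(1)$, (15) yields

$$0<b\big(1-\tfrac98\log2\big)\le a\le by .$$

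Now $\rho(1)=pb(1-y)$ and $a^2/(2k^2)\le y^2/8$. Therefore

$$\log\frac{pb}{z}\ \ge\ \log\frac1{1-y}-\frac{y^2}8\ \ge\ y\Big(1+\frac{3y}8+\frac{y^2}3\Big)\ >\ \frac87\,y, \tag{16}$$

where the last step uses $3y/8+y^2/3>0.145>1/7$.

To check (H1), observe that (16) gives

$$\frac zb\Big(1+\frac{b(a+b)}{k^2}\Big)\le p\,e^{-y}\,\frac{5+y}4\le p,$$

since $e^y\ge1+y+y^2/2\ge(5+y)/4$ for $y\ge0.3$. In particular, $r_0<1$.

To check (H2), integrate the identity $-(\rho/F)'=r^{-1}(h+\Lambda)\rho/F$ to get

$$\frac{\rho(r_0)}{F(r_0)}=\Lambda(1)+\int_{r_0}^1\frac{h+\Lambda}{r}\,d\log F. \tag{17}$$

Suppose that (H2) fails, that is, $\rho(r_0)/F(r_0)\le b$. Then $\Lambda\le\rho/F\le b$ on $[r_0,1]$. On this interval, (15) and the monotonicity of $\Theta$ give $h+\Lambda=1+\Theta-\delta\ge7b/8$. By (16) and (17),

$$\frac{\rho(r_0)}{F(r_0)}\ge b(1-y)+\frac{7b}8\log\frac{pb}z>b,$$

a contradiction.

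To check (H3), note that (4) and Lemma 4(c) give $rh'\le\kappa(\kappa+1)<k^2/4$ on $(r_1,\infty)$. It is thus enough to show that $r_1\ge1/2$. Otherwise $(\log\rho)''=(h-rh')/r^2>-k^2$ on $[1/2,1]$. Since $a/k^2\le1/4$, Taylor's formula would give

$$\log\rho\Big(1-\frac a{k^2}\Big)>\log\rho(1)+\frac{a^2}{k^2}-\frac{a^2}{2k^2}=\log z,$$

contrary to (4). Lemma 2 now proves (i).

The passage to (ii) and (iii) is standard. Let $f$ be $1$-Lipschitz and $Q(t)=\mu\{f\le t\}$. The functions $\min(1,(1-(f-t)/\varepsilon)_+)$ show that $\operatorname{Per}(\{f\le t\})\le Q'(t)$ wherever $Q'$ exists. By (i), the nondecreasing function $F^{-1}\circ Q$ has derivative at least $1$ almost everywhere on $\{1/2\le Q<1\}$. Hence

$$Q(t)\ge F(R)\ge1/2\quad\Longrightarrow\quad Q(t+x)\ge F(R+x),\qquad x>0.$$

Taking $f=\operatorname{dist}(\cdot,\Omega)$ and $t=0$ gives (ii). Taking $t=m(f(X))$ and $R=m(\|X\|)$, and using the continuity of $F$, gives (iii). □

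**REMARK 1.** (i) The norm is $1$-Lipschitz, so Theorem 1(iii) is the identity (3) and cannot be improved for any $x$. As $x\to\infty$, its right-hand side is equivalent to $\Sigma/(\alpha x^\alpha)$, which may be compared with (2). For lower deviations, the extremal function is $-\|\cdot\|$.

(ii) Fix $\alpha$ and let $d\to\infty$, with $X=\sqrt A\,G$. Since $\|G\|/\sqrt d\to1$ in probability, (3) identifies the limiting concentration function:

$$\lim_{d\to\infty}\ \sup_f P\big(f(X)-m(f(X))\ge x\sqrt d\,\big)=P\big(\sqrt A-m(\sqrt A)\ge x\big).$$

(iii) By a linear change of variables, Theorem 1 holds for every nondegenerate elliptically contoured stable vector, with the Euclidean structure defined by its dispersion matrix.

Lemma 2 also applies in dimensions not covered by (14).

**THEOREM 2.** (i) *There is an absolute constant $\alpha_0>0$ such that all the conclusions of Theorem 1 hold for $\alpha\le\alpha_0$ and every $d\ge2$.*

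(ii) *For every $0<\alpha<2$ and every $d\ge2$, all sufficiently large centered balls are optimal. Thus the extremal sets of small measure are the exteriors of centered balls.*

**PROOF.** Rescale again so that the ball is $B_1$, with $p=F(1)\ge1/2$. Take $k=1/3<k_d$ and $b=4$. Suppose that

$$h<4\ \text{ on }[1,\infty),\qquad \Lambda(1)\le\varepsilon, \tag{18}$$

where $\varepsilon$ is a small absolute constant. By Lemma 4(a), $a\ge1-\varepsilon>0$, and moreover $z\le e^{72}\rho(1)\le e^{72}\varepsilon p$. So (H1) holds for small $\varepsilon$. So does (H2), because (17) and $h+\Lambda\ge1$ give $\rho(r_0)/F(r_0)\ge\log(pb/z)>b$.

On $[r_1,1]$ we have $\rho\le z$, hence $F\ge p-z\ge1/4$ and $h\ge1-\Lambda\ge1-4z\ge1/2$. Integrating gives $z/\rho(1)\ge r_1^{-1/2}$, so $r_1\ge e^{-144}$. After decreasing $\varepsilon$, (H3) is therefore a consequence of

$$rh'(r)\le\varepsilon\qquad\text{whenever }r\ge e^{-144}\text{ and }h(r)\ge0. \tag{19}$$

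By Lemma 4, we have $h<1+\kappa$ and $\Lambda(1)\le\kappa$, and also $rh'\le\kappa(\kappa+1)$ where $h\ge0$. So (18) and (19) hold as soon as $\kappa$ is below an absolute constant. This proves (i).

For (ii), go back to the scale $X=\sqrt A\,G$. By the power series for $L'$, the functions $e^{\alpha y}L^{(i+1)}(y)$, $i=0,1,2$, are bounded on $\mathbb R$ and tend to $c(-\alpha)^i$ at $+\infty$, for some $c>0$. By dominated convergence,

$$e^{\alpha t}g^{(i)}(t)\longrightarrow c(-\alpha)^iE\|G\|^\alpha .$$

Thus $\Lambda\to0$, $h\to1+\alpha$ and $rh'\to0$ as $r\to\infty$. Hence (18) and (19) hold for $X/R$ when $R$ is large. □

When $\alpha$ is close to $2$, some restriction on the dimension is to be expected in view of (1). The one in Theorem 1 has the right order.

**THEOREM 3.** *There is an absolute constant $c>0$ with the following property. If $2\le d\le c/(2-\alpha)^2$, a half-space through the origin has strictly smaller perimeter than the centered ball of measure $1/2$, and (3) fails for all small $x>0$.*

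**PROOF.** By (10), we may rescale so that $X=SG$, with $S=(e^{W(U)}/\mathcal E)^{1/\kappa}$. The first coordinate $X_1$ has a continuous density. For $\kappa\ge1$, its value at $0$ is

$$\frac{E[1/S]}{\sqrt{2\pi}}\le\frac{\Gamma(1+1/\kappa)}{\sqrt{2\pi}}\le\frac1{\sqrt{2\pi}} .$$

This value is the perimeter of the half-space, and also the derivative of $-P(X_1\ge x)$ at $x=0$. Both assertions thus follow if $\rho(m(\|X\|))>1/\sqrt{2\pi}$ whenever $d(2-\alpha)^2$ is small enough.

Suppose that this inequality fails along a sequence of pairs $(\alpha,d)$ with $d(2-\alpha)^2\to0$. Passing to a subsequence, we may assume that $d$ is constant or tends to infinity. By (11),

$$0\le W(U)\le\sum_{n\geq1}(2n+1)c_nU^{2n}<\infty,$$

a bound which does not depend on $\alpha$. Since $\sqrt d/\kappa\to0$, we get $\sqrt d\log S\to0$ in probability.

If $d\to\infty$, the density of $\sqrt d\log(\|G\|/\sqrt d)$ converges uniformly to $e^{-t^2}/\sqrt\pi$, by Stirling's formula and unimodality. Adding the independent variable $\sqrt d\log S$ does not affect this convergence. The median of the sum then tends to $0$, and changing variables back gives $\rho(m(\|X\|))\to1/\sqrt\pi$.

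If $d$ is constant, the same argument gives $\rho(m(\|X\|))\to\rho_G(R)$, where $\rho_G$ and $R$ are the density and the median of $\|G\|$. Since $(\log\rho_G)''<-1$, we have $\rho_G(r)<\rho_G(R)e^{-(r-R)^2/2}$ on at least one side of $R$. Integrating over that side gives $\rho_G(R)>1/\sqrt{2\pi}$.

In both cases we reach a contradiction. □

**REMARK 2.** Let $d(\alpha)\ge2$ be the smallest integer such that (3) holds in all dimensions $d\ge d(\alpha)$. By Theorems 1 and 3, $d(\alpha)$ lies between two absolute multiples of $(2-\alpha)^{-2}$, and by Theorem 2 it equals $2$ for small $\alpha$. The constant $72$ is not claimed to be sharp. Apart from the cases in Theorem 2, the results above do not determine the extremal sets when (14) fails.

## REFERENCES

[1] Bakry, D. and Ledoux, M. (1996). Lévy–Gromov's isoperimetric inequality for an infinite dimensional diffusion generator. *Invent. Math.* **123** 259–281.

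[2] Barthe, F. and Maurey, B. (2000). Some remarks on isoperimetry of Gaussian type. *Ann. Inst. H. Poincaré Probab. Statist.* **36** 419–434.

[3] Bobkov, S. G. (1997). An isoperimetric inequality on the discrete cube, and an elementary proof of the isoperimetric inequality in Gauss space. *Ann. Probab.* **25** 206–214.

[4] Borell, C. (1975). The Brunn–Minkowski inequality in Gauss space. *Invent. Math.* **30** 207–216.

[5] Brascamp, H. J. and Lieb, E. H. (1976). On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation. *J. Funct. Anal.* **22** 366–389.

[6] Breton, J.-C. and Houdré, C. (2004). On finite range stable type concentration. arXiv:math/0412334.

[7] Breton, J.-C., Houdré, C. and Privault, N. (2004). Dimension free and infinite variance tail estimates on Poisson space. arXiv:math/0412346.

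[8] Byczkowski, T., Małecki, J. and Żak, T. (2026). Ehrhard-type inequalities for radial measures. arXiv:2611.27935.

[9] Byczkowski, T. and Żak, T. (2015). Extremal properties of one-dimensional Cauchy-type measures. *Probab. Math. Statist.* **35** 247–266.

[10] Cattiaux, P., Gozlan, N., Guillin, A. and Roberto, C. (2008). Functional inequalities for heavy tails distributions and application to isoperimetry. arXiv:0807.3112.

[11] Chambers, G. R. (2019). Proof of the log-convex density conjecture. *J. Eur. Math. Soc.* **21** 2301–2332.

[12] Feller, W. (1971). *An Introduction to Probability Theory and Its Applications* **II**, 2nd ed. Wiley, New York.

[13] Houdré, C. and Marchal, P. (2004). On the concentration of measure phenomenon for stable and related random vectors. *Ann. Probab.* **32** 1496–1508.

[14] Huang, Y., Tang, S. and Wang, S. (2026). From Cauchy to Gaussian: Sharp lower deviations and Ehrhard-type inequality. arXiv:2610.14880.

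[15] Ibragimov, I. A. (1956). On the composition of unimodal distributions. *Theory Probab. Appl.* **1** 255–260.

[16] Kanter, M. (1975). Stable densities under change of scale and total variation inequalities. *Ann. Probab.* **3** 697–707.

[17] Kolesnikov, A. V. and Zhdanov, R. I. (2010). On isoperimetric sets of radially symmetric measures. arXiv:1002.1829.

[18] Marchal, P. (2005). Measure concentration for stable laws with index close to 2. *Electron. Commun. Probab.* **10** 29–35.

[19] Simon, T. (2011). Multiplicative strong unimodality for positive stable laws. *Proc. Amer. Math. Soc.* **139** 2587–2595.

[20] Simon, T. (2010). On the unimodality of power transformations of positive stable densities. arXiv:1002.3813.

[21] Sudakov, V. N. and Tsirel'son, B. S. (1974). Extremal properties of half-spaces for spherically invariant measures. *Zap. Nauch. Sem. LOMI* **41** 14–24.

[22] Thompson, A. C. (1963). On certain contraction mappings in a partially ordered vector space. *Proc. Amer. Math. Soc.* **14** 438–443.
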